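\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\tn}[1]{\left\vert\kern-0.25ex\left\vert\kern-0.25ex\left\vert#1\right\vert\kern-0.25ex\right\vert\kern-0.25ex\right\vert}
\newcommand{\scalar}[1]{\left\langle#1\right\rangle}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vrad}{\operatorname{vrad}}
\newcommand{\Rad}{\operatorname{Rad}}

\begin{document}

\title{On the isotropic position of $2$-convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the isotropic position of a $2$-convex body has bounded
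mean-width and is a $2$-regular M-position, which answers a question of
Klartag and Milman. Our bounds on $M$ and $M^*$ depend optimally on the
$2$-convexity constant. More generally, both parameters are bounded
independently of the dimension for all uniformly convex bodies, and
whenever the norm and its dual have finite cotype. These facts are derived
from an extension of the Maurey--Pisier comparison theorem to arbitrary
log-concave random vectors, whose constants are of the right order in every
normed space.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the relation between the distribution of volume in a
convex body and the geometry of the associated norm. Let $K \subset \RR^n$
be a centrally-symmetric convex body, let $E_K = (\RR^n,\norm{\cdot}_K)$ be
the space with unit ball $K$, and write $\norm{\cdot}_K^*$ for the dual
norm. The body is called \emph{$2$-convex with constant $\alpha$} if its
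modulus of convexity
\[
\delta_K(\eps) = \inf\left\{ 1 - \norm{\tfrac{x+y}{2}}_K \ ; \
x,y \in K, \ \norm{x-y}_K \geq \eps \right\}
\]
is at least $\alpha\eps^2$ on $(0,2]$; necessarily $\alpha \leq 1/8$. It is
\emph{isotropic} if $|K|=1$ and
$\int_K \scalar{x,v}^2 dx = L_K^2 |v|^2$ for all $v \in \RR^n$. With
$\sigma$ the uniform probability measure on the sphere and $D_n$ the
Euclidean unit ball, put
\[
M(K) = \int \norm{\theta}_K d\sigma(\theta), \quad
M^*(K) = \int \norm{\theta}^*_K d\sigma(\theta), \quad
\vrad(K) = \left(\frac{|K|}{|D_n|}\right)^{1/n}.
\]
One always has $1/M(K) \leq \vrad(K) \leq M^*(K)$.

\medskip

Klartag and Milman \cite{KM} obtained three kinds of results for
$2$-convex bodies: the bound $L_K \leq C/\sqrt{\alpha}$ (first proved by
Schmuckenschl\"ager), a central limit theorem, and relations between the
classical positions. The first two have since been superseded by theorems
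valid for all convex bodies. Indeed, $L_K \leq C$ by the work of Klartag
and Lehec \cite{KL}, which builds on Guan \cite{Guan}, and the central
limit theorem \cite{KCLT} is now known with the rate $C/n$ \cite{KBCG}.

The results on positions are different, since they fail for general bodies.
It is shown in \cite{KM} that an isotropic $2$-convex body contains
$c\sqrt{\alpha n}\,D_n$, is in a $1$-regular M-position, and satisfies
\[
M^*(K) \leq C(\alpha)\, n^{1/4} \vrad(K).
\]
Here $K$ is in an \emph{$a$-regular M-position} with constant $\beta$ if
the covering numbers of $K' = K/\vrad(K)$ satisfy
\[
N(K',tD_n), \ N((K')^\circ,tD_n) \leq \exp(\beta n/t^a)
\qquad \text{for all } t \geq 1.
\]
At the end of \cite[Section 4]{KM} it is asked whether the isotropic
position of a $2$-convex body is $2$-regular, which would reduce $n^{1/4}$
to $\log n$. Later estimates made no use of $2$-convexity. E.~Milman
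\cite{EM15} obtained the factor $\log^2 n$, and the best bounds we know of
in the isotropic position are
\begin{equation}\label{eq:known}
M^*(K) \leq C\sqrt{\log n}\, \vrad(K), \qquad
M(K) \leq C \sqrt{\log n}\,/\vrad(K),
\end{equation}
due to Bizeul \cite{Biz} and to Bizeul and Klartag \cite{BK} (see
\cite{Biz} for this form of the latter). Paouris and Pathak \cite{PP}
proved the same bounds in another position, together with $2$-regularity up
to a factor $\log t$. These logarithms are all needed for general bodies.
For $2$-convex bodies they may be removed:

\begin{thm}\label{thm:2convex}
Let $K \subset \RR^n$ be isotropic and $2$-convex with constant $\alpha$.
Then:
\[
M^*(K) \leq \frac{C}{\sqrt{\alpha}} \vrad(K), \qquad
M(K) \leq \frac{C\sqrt{\log(1/\alpha)}}{\vrad(K)},
\]
where $C>0$ is a universal constant. In particular, $K$ is in a $2$-regular
M-position with constant $C'/\alpha$. In both displayed inequalities the
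dependence on $\alpha$ is best possible.
\end{thm}

Much less than $2$-convexity is responsible for this. For a random vector
$Y$ in a normed space $E$, write $\tn{Y} = (\EE\norm{Y}^2)^{1/2}$. Let
$\gamma(E)$ be the least constant for which
\[
\tn{\sum g_i x_i} \leq \gamma(E) \tn{\sum \eps_i x_i}
\]
for all finite sequences $x_i \in E$, where the $g_i$ are independent
standard Gaussians and the $\eps_i$ are independent signs. By a theorem of
Maurey and Pisier \cite{MP}, $\gamma(E)$ is finite exactly when $E$ has
finite cotype. Quantitatively (see Lemma \ref{lem:gamma}), for
$2 \leq q < \infty$:
\begin{equation}\label{eq:gamma}
\gamma(E) \leq C\sqrt{q\log(2C_q(E))}, \qquad
\gamma(E),\ \gamma(E^*) \leq \sqrt{\pi/2}\,\norm{\Rad(E)},
\end{equation}
where $C_q$ is the cotype-$q$ constant and $\Rad$ is the Rademacher
projection.

\begin{thm}\label{thm:bodies}
Every isotropic centrally-symmetric convex body $K \subset \RR^n$
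satisfies:
\[
M^*(K) \leq C \gamma(E_K^*) \vrad(K), \qquad
M(K) \leq C\gamma(E_K)/\vrad(K).
\]
\end{thm}

Since $C_2(E) \leq \sqrt{\dim E}$, this contains (\ref{eq:known}) for
symmetric bodies. It gives dimension-free bounds for all uniformly convex
bodies, whatever their modulus, and for subspaces of quotients of $L_p$ and
of the Schatten classes in the whole range $1<p<\infty$.

\medskip

Behind Theorem \ref{thm:bodies} is a comparison between a centered
log-concave random vector $X$ and the centered Gaussian vector $G_X$ having
the same covariance. In dimension $n \geq 2$, the ratio $\tn{X}/\tn{G_X}$
lies between $c/\sqrt{\log n}$ and $C\sqrt{\log n}$. The upper bound is due
to Eldan and Lehec \cite{EL} and the lower one to Bizeul and Klartag
\cite{BK}, both combined with the third-moment estimate in \cite{Letwin};
see \cite[Theorem 1.2]{Biz}. Dimension-free bounds are classical when $X$
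has independent coordinates and the norm has finite cotype \cite{MP}. For
general $X$, cotype $2$ yields an upper bound and type $2$ a lower bound
(cf.\ \cite[Section 3]{EM06}). Our main result determines the correct
constant in each normed space.

\begin{thm}\label{thm:main}
Let $E$ be a finite-dimensional normed space. For every centered
log-concave random vector $X$ in $E$:
\begin{equation}\label{eq:main}
\frac{c}{\gamma(E)} \tn{G_X} \leq \tn{X} \leq C\gamma(E)\tn{G_X},
\end{equation}
where $c,C>0$ are universal constants. For every $E$, each of the two
inequalities is attained, up to a universal factor, by some $X$.
\end{thm}

Here $X$ may be supported on a subspace. By Borell's lemma, $\tn{X}$ may be
replaced by $\EE\norm{X}$, and likewise for $G_X$.

The proof follows the stochastic localization scheme of \cite{EL,BK}. In
those works the logarithm is the cost of keeping \emph{all} eigenvalues of
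the covariance process under control. We allow a bad spectral subspace, and
prove two statements about it. The orthogonal projection onto it has an
exponentially small expectation \emph{as an operator} (Proposition
\ref{prop:tail}), and in a space of finite cotype such a projection
contributes little to a stochastic integral (Proposition
\ref{prop:contraction}).

For the first statement we rely on the recent solution of the
Kannan--Lov\'asz--Simonovits conjecture, quoted as Theorem \ref{thm:KLS}.
The question of \cite{KM} itself can be settled without it, by a short
argument that we present first.

\medskip

The paper is arranged as follows. Section \ref{sec:volume} contains the
short argument just mentioned. Section \ref{sec:contraction} deals with
cotype and stochastic integrals, and Section \ref{sec:covariance} with the
covariance process. Theorem \ref{thm:main} is proved in Section
\ref{sec:comparison}, and Theorems \ref{thm:2convex} and \ref{thm:bodies}
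in Section \ref{sec:positions}. The letters $c,C,c_0$ etc.\ stand for
positive universal constants, and $A \approx B$ means $cA \leq B \leq CA$.
Inequalities between symmetric matrices refer to the positive semi-definite
order, and $G$ is always a standard Gaussian vector in $\RR^n$.

\section{Volumetric properties}\label{sec:volume}

Recall that the type-$2$ constant $T_2(E)$ and the cotype-$q$ constant
$C_q(E)$ are the best constants in:
\[
\frac{1}{C_q(E)}\Big(\sum \norm{x_i}^q\Big)^{1/q} \leq
\tn{\sum \eps_i x_i} \leq T_2(E)\Big(\sum\norm{x_i}^2\Big)^{1/2}.
\]
If $K$ is $2$-convex with constant $\alpha$, then by \cite[Lemmas 3.1, 4.3
and 4.4]{KM}:
\begin{equation}\label{eq:KM}
C_2(E_K), \ T_2(E_K^*), \ \norm{\Rad(E_K)} \leq C/\sqrt{\alpha}.
\end{equation}

The next proposition combines the Cram\'er--Rao inequality with a use of
type $2$ which may be found in \cite[Section 3]{EM06}.

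\begin{prop}\label{prop:type2}
For any isotropic centrally-symmetric convex body $K \subset \RR^n$:
\[
M^*(K) \leq 3\, T_2(E_K^*) \sqrt{n}\, L_K.
\]
\end{prop}

\begin{proof}
Let $Y$ have density $e^{-\norm{y}_K}/n!$, and let $\xi$ be the gradient of
$\norm{\cdot}_K$ at $Y$. Then $\xi$ is symmetric and $\norm{\xi}_K^*=1$
almost surely. For a unit vector $v$, integration over the level sets of
the norm and integration by parts give, respectively:
\[
\EE\scalar{Y,v}^2 = (n+1)(n+2)L_K^2, \qquad
\EE \scalar{\xi,v}\scalar{Y,v} = 1.
\]
By Cauchy--Schwarz, the covariance of $\xi$ is at least
$((n+2)L_K)^{-2} I$. We now work in $E_K^*$. Independent copies of $\xi$
satisfy $\tn{\xi_1+\cdots+\xi_N} \leq T_2(E_K^*)\sqrt{N}$, so
$\tn{G_\xi} \leq T_2(E_K^*)$ by the central limit theorem. Gaussian
averages of a convex function increase with the covariance, and hence:
\[
\sqrt{n}\, M^*(K) \leq \tn{G} \leq (n+2) L_K T_2(E_K^*). \qedhere
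\]
\end{proof}

For an isotropic $2$-convex body, (\ref{eq:KM}) and the bound
$L_K \leq C/\sqrt{\alpha}$ now give $M^*(K) \leq (C/\alpha)\vrad(K)$. Also
$M(K) \leq C/(\sqrt{\alpha}\vrad(K))$, because
$K \supset c\sqrt{\alpha n}\,D_n$. Sudakov's inequality,
\begin{equation}\label{eq:Sudakov}
\log N(L,tD_n) \leq C n (M^*(L)/t)^2,
\end{equation}
applied to $K'$ and to its polar, shows that the position is $2$-regular.
This argument is confined to type $2$, and we turn to the general case.

\section{Cotype and stochastic integrals}\label{sec:contraction}

We begin with (\ref{eq:gamma}). These estimates are of a standard kind, and
we include the proofs in order to track the constants.

\begin{lem}\label{lem:gamma}
The inequalities (\ref{eq:gamma}) hold for every normed space $E$.
\end{lem}

\begin{proof}
Normalize so that $\tn{\sum\eps_i x_i}=1$. Fix $s>0$, and put
$p = \mathbb{P}(|g_1|>s) \leq e^{-s^2/2}$ and $m = \lfloor 1/p \rfloor$.
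With $u_i$ independent and uniform in $[0,1)$, set
\[
Y_j = \sum_i 1_{\{(j-1)p \leq u_i < jp\}}\, \eps_i x_i,
\qquad j=1,\ldots,m.
\]
Then $\tn{\sum_j \pm Y_j} \leq 1$ for all choices of signs, and
$\tn{Y_1} \leq 1$. The cotype inequality and Jensen's inequality yield
$m^{1/q}\tn{Y_1} \leq C_q(E)$. Writing
$|g_i| = \int_0^\infty 1_{\{|g_i|>s\}} ds$, we obtain:
\[
\tn{\sum g_i x_i} \leq \int_0^\infty
\min\big(1, 2C_q(E) e^{-s^2/(2q)}\big) ds \leq C\sqrt{q\log(2C_q(E))}.
\]
Next, let $s_i = N^{-1/2}\sum_{j \leq N}\eps_{ij}$ with $N$ odd. The
Rademacher projection of $\sum \operatorname{sign}(s_i)x_i$ is
$\EE|s_1| \sum s_i x_i$. Letting $N \to \infty$ gives
$\gamma(E) \leq \sqrt{\pi/2}\norm{\Rad(E)}$, and it remains to recall that
$\norm{\Rad(E^*)} = \norm{\Rad(E)}$.
\end{proof}

It is convenient to work with another parameter. Let $m(E)$ be the least
integer $m$ such that
\begin{equation}\label{eq:doubling}
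\tn{Y_1+\cdots+Y_m} \geq 2\tn{Y_1}
\end{equation}
for all i.i.d.\ symmetric square-integrable random vectors $Y_j$ in $E$,
and put $\lambda(E) = \log m(E)$. One-dimensional examples show that
$m(E) \geq 4$, so $\lambda(E) \geq 1$. Passing to a subspace does not
increase $\lambda(E)$.

\begin{lem}\label{lem:lambda}
$\lambda(E) \leq C\gamma(E)^2$.
\end{lem}

\begin{proof}
Conditioning first on the $Y_j$, and then on the $g_j$:
\[
\gamma(E)\tn{\sum Y_j} \geq \tn{\sum g_jY_j} \geq
\big(\EE\max_{j\leq m} g_j^2\big)^{1/2}\tn{Y_1}
\geq c\sqrt{\log m}\,\tn{Y_1}. \qedhere
\]
\end{proof}

For the remainder of the section $E = (\RR^n,\norm{\cdot})$,
$\lambda = \lambda(E)$ and $\ell = \tn{G}$. Testing against a norming
functional shows that $\norm{y} \leq \ell |y|$ for all $y$. We consider
integrals $\int_0^1 S_u dW_u$, where $W$ is a Brownian motion in some
$\RR^N$ and $S$ is a progressively measurable process of $n \times N$
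matrices. The following observation is due to Maurey and is used in
\cite{EL}.

\begin{lem}\label{lem:Maurey}
If $S_uS_u^T \leq I$ for all $u$, then $\tn{\int_0^1 S\,dW} \leq \ell$.
\end{lem}

\begin{proof}
Let $W'$ be an independent Brownian motion in $\RR^n$. By L\'evy's
characterization, both vectors
$\int_0^1 S\,dW \pm \int_0^1 (I-SS^T)^{1/2}dW'$ are standard Gaussian.
Take their average.
\end{proof}

We wish to improve this when $\EE S_uS_u^T$ is small. In the proof of Lemma
\ref{lem:gamma} we used many disjoint copies of a rare event, as Maurey and
Pisier do. Random subspaces cannot be made orthogonal in this way, but the
next lemma says that independent copies overlap very little. No factor
depending on $n$ appears in it.

\begin{lem}\label{lem:overlap}
Let $0<\delta<1$ and $m \leq \delta^{-1/4}$. Let $T_1,\ldots,T_m$ be
independent random symmetric matrices with $0 \leq T_j \leq I$ and
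$\EE T_j \leq \delta I$, and let $\Sigma = \sum T_j$. Then for $\tau>0$:
\[
\EE\, 1_{(\tau,\infty)}(\Sigma) \leq e^2\delta^{\tau/2} I.
\]
\end{lem}

\begin{proof}
Fix a unit vector $v$. If there are $p$ distinct indices among
$j_1,\ldots,j_k$, then $\EE|T_{j_k}\cdots T_{j_1}v|^2 \leq \delta^p$. This
follows by induction on $k$. If $j_k$ has occurred before, use that
$T_{j_k}$ is a contraction. Otherwise $T_{j_k}$ is independent of the
vector on which it acts, and $\EE T_{j_k}^2 \leq \delta I$.

There are at most $\binom{m}{p}p^k$ such sequences of indices (with
$0^0=1$). Expanding the exponential, we get for $h>0$:
\[
\big(\EE|e^{h\Sigma}v|^2\big)^{1/2} \leq
\sum_{k \geq 0}\frac{h^k}{k!}\sum_{p=0}^m\binom{m}{p}p^k\delta^{p/2}
= (1+e^h\sqrt{\delta})^m.
\]
For $e^h = \delta^{-1/4}$ the right-hand side is at most $e$, while
$1_{(\tau,\infty)}(\Sigma) \leq \delta^{\tau/2}e^{2h\Sigma}$.
\end{proof}

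\begin{prop}\label{prop:contraction}
Let $0<\delta \leq 1$. If $S_uS_u^T \leq I$ and
$\EE S_uS_u^T \leq \delta I$ for all $u \in [0,1]$, then:
\[
\tn{\int_0^1 S\,dW} \leq e^4\,\delta^{1/(6\lambda)}\,\ell.
\]
\end{prop}

\begin{proof}
For $s \geq 0$, let $\Psi(s)$ be the supremum of
$\tn{\int_0^1 S\,dW}/\ell$ over all filtered probability spaces, all $N$,
and all processes satisfying the hypotheses with $\delta = e^{-s}$. Lemma
\ref{lem:Maurey} gives $\Psi \leq 1$, and It\^o's isometry gives
$\Psi(s) \leq \sqrt{n}\,e^{-s/2}$. Thus, with $\beta = 1/(6\lambda)$, the
number $H = \sup_s e^{\beta s}\Psi(s)$ is finite. We must show that
$H \leq e^4$.

Suppose that $\beta s \geq 4$, and let $Y = \int_0^1 S\,dW$ be admissible
for $\Psi(s)$. Multiplying $S$ by an independent sign, we may assume that
$Y$ is symmetric. Put $l = \lfloor s/(4\lambda) \rfloor$ and
$m = m(E)^l \leq e^{s/4}$, and take $m$ independent copies
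$(S^j,W^j,Y_j)$. Applying (\ref{eq:doubling}) $l$ times:
\begin{equation}\label{eq:growth}
\tn{Y_1+\cdots+Y_m} \geq 2^l\tn{Y} \geq \tfrac12 e^{\beta s}\tn{Y}.
\end{equation}
The sum equals $\int_0^1 \mathbf{S}\,d\mathbf{W}$, where
$\mathbf{S} = (S^1,\ldots,S^m)$ is an $n \times mN$ matrix and
$\mathbf{W}$ is a Brownian motion in $\RR^{mN}$. Lemma \ref{lem:overlap}
applies to $\Sigma_u = \mathbf{S}_u\mathbf{S}_u^T = \sum_j S^j_u(S^j_u)^T$.
Decompose:
\[
\mathbf{S}_u = 1_{[0,8]}(\Sigma_u)\mathbf{S}_u
+ \sum_{i \geq 8} 1_{(i,i+1]}(\Sigma_u)\mathbf{S}_u.
\]
The first term has operator norm at most $\sqrt{8}$. The $i$-th term,
divided by $\sqrt{i+1}$, is admissible for $\Psi(si/4)$, because
$\EE 1_{(i,i+1]}(\Sigma_u) \leq e^{2-si/2}I \leq e^{-si/4}I$. Combining
this with (\ref{eq:growth}) and taking the supremum over $Y$:
\[
e^{\beta s}\Psi(s) \leq 2\sqrt{8} + 2\sum_{i \geq 8}\sqrt{i+1}\,\Psi(si/4)
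\leq 6 + 2H\sum_{i\geq 8}\sqrt{i+1}\,e^{-i} \leq 6 + \frac{H}{2}.
\]
When $\beta s \leq 4$ we have $e^{\beta s}\Psi(s) \leq e^4$. Therefore
$H \leq \max(e^4, 6+H/2)$, and so $H \leq e^4$.
\end{proof}

\begin{cor}\label{cor:Lipschitz}
Let $F:\RR^n \to \RR^n$ be a random map, independent of $G$, which is
$1$-Lipschitz in the Euclidean metric and satisfies
$\EE[F(G) \mid F] = 0$. Then $\tn{F(G)} \leq \ell$. If the covariance of
$F(G)$ is at most $\delta I$, where $0<\delta \leq 1$, then:
\[
\tn{F(G)} \leq C\delta^{1/(12\lambda)}\ell.
\]
\end{cor}

\begin{proof}
Realize $G$ as $W_1$, in a filtration $(\F_u)$ for which $F$ is
$\F_0$-measurable. By the Clark--Ocone formula, $F(G) = \int_0^1 S\,dW$
with $S_u = \EE[\nabla F(W_1) \mid \F_u]$. These matrices are contractions,
so the first claim follows from Lemma \ref{lem:Maurey}. Since $S$ is a
martingale, $\EE S_uS_u^T$ is non-decreasing in $u$. Its integral is at
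most $\delta I$, and hence $\EE S_uS_u^T \leq \sqrt{\delta}\,I$ for
$u \leq 1-\sqrt{\delta}$. Use Proposition \ref{prop:contraction} on this
interval. By Lemma \ref{lem:Maurey} and scaling, the remaining interval
contributes at most $\delta^{1/4}\ell$.
\end{proof}

\section{The covariance process}\label{sec:covariance}

A probability measure is called isotropic if it is centered and has
identity covariance. We use the following theorem of Bizeul, Klartag and
Lehec \cite[Theorem 1.1]{BKL}, whose proof rests on a criterion of Song and
Zhang. See also \cite{BaKa}.

\begin{thm}\label{thm:KLS}
There is a universal constant $C_P$ such that
$\operatorname{Var}_\nu(f) \leq C_P\int|\nabla f|^2d\nu$ for every
isotropic log-concave probability measure $\nu$ on $\RR^n$ and every
locally Lipschitz $f \in L_2(\nu)$.
\end{thm}

Let $\Lambda(z) = \log\int e^{\scalar{z,x}}d\nu(x)$, and let
$\kappa_r(\nu) = \nabla^r\Lambda(0)$ be the $r$-th cumulant tensor. Tensor
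powers of $\RR^n$ carry the Hilbert--Schmidt norm. The case $k=1$ of the
next lemma is proved in \cite{BKL} on the way to Theorem \ref{thm:KLS}. We
deduce the general case from that theorem by means of Appell polynomials,
which are also used in \cite{BaKa}.

\begin{lem}\label{lem:cumulants}
There is a universal $b \geq 1$ with the following property. Let $\nu$ be
isotropic, log-concave and compactly supported, and let $r=k+l$ with
$k,l \geq 1$. Then $\kappa_r(\nu)$, as a bilinear form on
$(\RR^n)^{\otimes k}\times(\RR^n)^{\otimes l}$, has norm at most
$b^r(r-1)!$.
\end{lem}

\begin{proof}
Define polynomials $\mathcal{P}_k$, with values in the symmetric
$k$-tensors, by
\[
e^{\scalar{z,x}-\Lambda(z)}
= \sum_{k\geq 0}\scalar{\mathcal{P}_k(x),z^{\otimes k}}.
\]
For $k \geq 1$ and a symmetric tensor $T$, the function
$\scalar{\mathcal{P}_k,T}$ has mean zero, and its $i$-th partial derivative
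is $\scalar{\mathcal{P}_{k-1},T(e_i,\cdot)}$. By Theorem \ref{thm:KLS} and
induction, $\int\scalar{\mathcal{P}_k,T}^2d\nu \leq C_P^k|T|^2$. Hence the
bilinear form $\mathcal{M}_{kl} = \int\mathcal{P}_k\otimes\mathcal{P}_l\,d\nu$
has norm at most $C_P^{(k+l)/2}$. Now, near the origin:
\[
\Lambda(z+w)-\Lambda(z)-\Lambda(w) =
\log\Big(1+\sum_{k,l\geq1}\mathcal{M}_{kl}(z^{\otimes k},w^{\otimes l})\Big).
\]
Comparing terms of bidegree $(k,l)$ shows that, on pairs of symmetric
tensors:
\[
\frac{\kappa_r(\nu)}{k!\,l!} = \sum_{j \geq 1}\frac{(-1)^{j-1}}{j}
\sum_{\substack{k_1+\cdots+k_j=k\\ l_1+\cdots+l_j=l}}
\mathcal{M}_{k_1l_1}\otimes\cdots\otimes\mathcal{M}_{k_jl_j},
\]
where all $k_i,l_i \geq 1$. There are at most $2^r$ terms, each of norm at
most $C_P^{r/2}$. The form $\kappa_r(\nu)$ depends only on the symmetric
parts of its arguments, and $k!\,l! \leq (r-1)!$. So $b = 2\sqrt{C_P}$ will
do.
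\end{proof}

Fix an isotropic, log-concave, compactly supported $\mu$. For
$\theta \in \RR^n$ and a symmetric matrix $B$, let $\mu_{\theta,B}$ be the
probability measure proportional to
$e^{\scalar{\theta,x}-\scalar{Bx,x}/2}d\mu(x)$. It is log-concave when
$B \geq 0$. Denote its barycenter, covariance and cumulants by $a$, $A$ and
$\kappa_r$, and set:
\[
R = (I+A)^{-1}, \qquad U = I-2R = (A-I)(A+I)^{-1}.
\]
These are smooth bounded functions of $(\theta,B)$, with $0<R \leq I$ and
$-I \leq U \leq I$. We run Eldan's stochastic localization \cite{Eldan}
with $R$ as the control matrix:
\[
d\theta_t = R_t\,dW_t + R_t^2a_t\,dt, \qquad dB_t = R_t^2\,dt,
\qquad (\theta_0,B_0) = (0,0).
\]
The coefficients are smooth and bounded, so the solution exists for all
times. Let $(\F_t)$ be the filtration of the Brownian motion $W$, and let
$\mu_t = \mu_{\theta_t,B_t}$. By It\^o's formula the density
$p_t = d\mu_t/d\mu$ satisfies
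$dp_t(x) = p_t(x)\scalar{x-a_t,R_t\,dW_t}$. Consequently $\mu_t$ is a
martingale, and:
\begin{equation}\label{eq:martingale}
da_t = A_tR_t\,dW_t = \tfrac12(I+U_t)\,dW_t, \qquad
\EE[A_t \mid \F_s] \leq A_s \quad (s \leq t).
\end{equation}

Let $\mathcal{L}$ be the generator of $(\theta_t,B_t)$, a second order
differential operator with smooth coefficients. Writing
$\partial_p = \partial/\partial\theta_p$ and summing over repeated indices:
\begin{equation}\label{eq:product}
\mathcal{L}(fg) = f\mathcal{L}g+g\mathcal{L}f
+(R^2)_{pq}\,\partial_pf\,\partial_qg.
\end{equation}
The generator annihilates $\int e^{\scalar{z,x}}d\mu_{\theta,B}$, so the
logarithm $\Lambda(z)$ of this integral satisfies
$\mathcal{L}\Lambda(z) = -\frac12|R(\nabla\Lambda(z)-a)|^2$. Differentiate
at $z=0$, as in \cite{BKL}. For the entry $\kappa_J$ of $\kappa_r$ indexed
by a list $J$ of $r \geq 2$ indices, this gives:
\begin{equation}\label{eq:Lkappa}
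\partial_p\kappa_J = \kappa_{Jp}, \qquad
\mathcal{L}\kappa_J = -\frac12\sum_{J',J''}
\kappa_{J'p}(R^2)_{pq}\kappa_{J''q},
\end{equation}
where the sum is over the $2^r-2$ ordered splittings of $J$ into two
non-empty sublists. In particular $\mathcal{L}A = -AR^2A = -(I-R)^2$, and
therefore:
\begin{equation}\label{eq:LR}
\partial_pR = -R(\partial_pA)R, \qquad
\mathcal{L}R = RAR^2AR + (R^2)_{pq}\,R(\partial_pA)R(\partial_qA)R.
\end{equation}

\medskip

We shall need high powers of $\mathcal{L}$, and we record the resulting
expressions by graphs. Fix a unit vector $v$. A \emph{diagram} is a finite
multigraph without loops, having two terminal vertices of degree one, whose
other vertices are \emph{$R$-vertices} of degree two and
\emph{$\kappa$-vertices} of degree at least two, such that:
\begin{enumerate}
\item[(a)] all neighbours of a $\kappa$-vertex are $R$-vertices;
\item[(b)] the vertices can be linearly ordered, with the terminals first
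and last, so that every other vertex has both an earlier and a later
neighbour.
\end{enumerate}
Place $v$ at the terminals, $R$ at the $R$-vertices and $\kappa_r$ at each
$\kappa$-vertex of degree $r$, and contract indices along the edges. This
defines a function of $(\theta,B)$, which we identify with the diagram. For
instance, $\scalar{R^jv,v}$ is a path. The \emph{weight} $w(\Gamma)$ of a
diagram $\Gamma$ is the product of $b^r(r-1)!$ over its $\kappa$-vertices,
where $r$ is the degree. The weight of a linear combination
$\sum c_i\Gamma_i$ is $\sum|c_i|w(\Gamma_i)$. Condition (b) lets us read a
diagram as a composition of operators, a device we borrow from Mingo and
Speicher \cite{MS}.

\begin{lem}\label{lem:value}
If $B \geq 0$, then $|\Gamma(\theta,B)| \leq w(\Gamma)$ for every diagram
$\Gamma$.
\end{lem}

\begin{proof}
We have $\kappa_r = (A^{1/2})^{\otimes r}\kappa_r(\nu)$, where $\nu$ is an
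isotropic affine image of $\mu_{\theta,B}$. By (a), the factors $A^{1/2}$
may be absorbed into the adjacent $R$-vertices. Each of these then carries
$R$, $A^{1/2}R$ or $AR$, all of which are contractions. Now contract the
vertices one at a time, in the order given by (b), starting from $v$. At
each stage we hold a tensor indexed by the edges that join the vertices
already treated to the others. The next non-terminal vertex acts on it as
an operator from its incoming edges to its outgoing edges, tensored with
the identity. Both sets of edges are non-empty, so for a $\kappa$-vertex
Lemma \ref{lem:cumulants} bounds the norm of this operator. At the last
step we take the scalar product with $v$.
\end{proof}

\begin{lem}\label{lem:closure}
If $\Gamma$ has at most $N$ $R$-vertices, then $\mathcal{L}\Gamma$ is a
linear combination of diagrams with at most $N+4$ $R$-vertices, of weight
at most $15b^6N^2w(\Gamma)$.
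\end{lem}

\begin{proof}
By a \emph{link} we mean a new edge subdivided by two $R$-vertices; it
represents $(R^2)_{pq}$. Note that by (a), the degrees of the
$\kappa$-vertices sum to at most $2N$. According to (\ref{eq:product}),
(\ref{eq:Lkappa}) and (\ref{eq:LR}), there are three kinds of terms in
$\mathcal{L}\Gamma$.

\emph{Two distinct vertices are differentiated, and the two new indices are
joined by a link.} A $\kappa$-vertex of degree $r$ gains an edge, which
multiplies the weight by $br$. An $R$-vertex becomes a path
$R,\kappa_3,R$, with the new index at $\kappa_3$, which multiplies the
weight by $2b^3$. The sum of these factors over all vertices is at most
$4b^3N$. So these terms have weight at most $8b^6N^2w(\Gamma)$ in total.

\emph{$\mathcal{L}$ acts on an $R$-vertex.} The vertex becomes either a
path $R,\kappa_2,R,R,\kappa_2,R$, or a path $R,\kappa_3,R,\kappa_3,R$ whose
two $\kappa$-vertices are joined by a link. The total weight is at most
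$N(b^4+4b^6)w(\Gamma)$.

\emph{$\mathcal{L}$ acts on a $\kappa$-vertex of degree $r$.} The vertex
splits into two, which are joined by a link, and each of which keeps at
least one old edge. Summing over the splittings, the weight is multiplied
by:
\[
\frac12\sum_{j=1}^{r-1}\binom{r}{j}\frac{b^{r+2}\,j!\,(r-j)!}{b^r(r-1)!}
= \frac{b^2r(r-1)}{2}.
\]
The total weight is at most $2b^2N^2w(\Gamma)$.

These bounds add up to at most $15b^6N^2w(\Gamma)$. In every case at most
four $R$-vertices are added, and (a) is preserved. As for (b), it clearly
survives subdividing an edge, and adding an edge between two distinct
non-terminal vertices. Consider finally the splitting of a vertex. Some
incoming edge and some outgoing edge go to different halves, since
otherwise all old edges would go to the same half. Put the two halves in
the place of the old vertex, the one with that incoming edge being first.
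The new edge between them supplies the neighbours required in (b).
\end{proof}

We can now prove the estimate on which the rest depends. Exponential bounds
for the expected \emph{number} of exceptional eigenvalues go back to Guan
\cite{Guan}; see also \cite{PP}. Those concern the trace, whereas
Proposition \ref{prop:contraction} requires a bound in every direction.

\begin{prop}\label{prop:tail}
For all $t>0$ and all integers $k \geq 1$:
\begin{equation}\label{eq:moments}
\EE\,(I+A_t)U_t^{2k} \leq (Ckt)^kI.
\end{equation}
Consequently there is a universal $c_0 \in (0,1)$ such that the spectral
projection $P_t = 1_{(1/4,\infty)}(|U_t|)$ satisfies:
\begin{equation}\label{eq:tail}
\EE\,(I+A_t)P_t \leq e^{-c_0/t}I \qquad \text{for } 0<t \leq c_0.
\end{equation}
\end{prop}

\begin{proof}
Since $I+A = R^{-1}$, the function $f = \scalar{(I+A)U^{2k}v,v}$ equals
\[
1+\scalar{Av,v}+\sum_{j=1}^{2k}\binom{2k}{j}(-2)^j\scalar{R^{j-1}v,v}.
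\]
The last sum is a combination of diagrams with at most $2k$ $R$-vertices,
of weight at most $9^k$. The term $\scalar{Av,v}$ is not a diagram, but
$\mathcal{L}\scalar{Av,v} = -\scalar{(I-R)^2v,v}$ is a combination of
diagrams of weight $4$. Apply Lemma \ref{lem:closure} repeatedly, always
with $N \leq 6k$, and then Lemma \ref{lem:value}. We find that
$|\mathcal{L}^kf| \leq (C'k^2)^k$ whenever $B \geq 0$.

On the other hand $U$ vanishes at $(0,0)$, because $\mu$ is isotropic. Thus
all derivatives of $f$ of order less than $2k$ vanish there, and
$\mathcal{L}^jf(0,0) = 0$ for $j<k$. Each $\mathcal{L}^jf$ is bounded
together with its $\theta$-gradient, being a polynomial in $R$ and the
cumulants. We may therefore use Dynkin's formula $k$ times:
\[
\EE f(\theta_t,B_t) = \int_0^t\frac{(t-s)^{k-1}}{(k-1)!}\,
\EE\,\mathcal{L}^kf(\theta_s,B_s)\,ds \leq \frac{(C'k^2t)^k}{k!}
\leq (eC'kt)^k.
\]
This is (\ref{eq:moments}). As $(I+A_t)P_t \leq 16^k(I+A_t)U_t^{2k}$, the
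choice $c_0 = 1/(32eC)$ and $k = \lfloor 2c_0/t\rfloor \geq c_0/t$ gives
(\ref{eq:tail}).
\end{proof}

\section{Comparison with Gaussian vectors}\label{sec:comparison}

\begin{prop}\label{prop:comparison}
Let $X$ be a centered log-concave random vector in a finite-dimensional
normed space $E$, and let $\lambda = \lambda(E)$. Then:
\[
\frac{c}{\sqrt{\lambda}}\tn{G_X} \leq \tn{X} \leq C\sqrt{\lambda}\,\tn{G_X}.
\]
\end{prop}

\begin{proof}
Restricting to the span of the support and choosing coordinates, we may
assume that the law $\mu$ of $X$ is isotropic in $\RR^n$. We may also
assume that it is compactly supported: condition on a large ball, restore
isotropy, and pass to the limit. We use the notation of Sections
\ref{sec:contraction} and \ref{sec:covariance}. Set $t = c_1/\lambda$,
where the universal constant $c_1 \leq c_0$ is so small that
$e^{4-c_0/(6c_1)} \leq 1/4$. Since $\EE\mu_t = \mu$, we may realize $X$ so
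that its conditional law given $\F_t$ is $\mu_t$.

\smallskip
\emph{The lower bound.} By (\ref{eq:martingale}):
\[
2a_t = W_t+\int_0^tU_s(I-P_s)\,dW_s+\int_0^tU_sP_s\,dW_s.
\]
We have $\tn{W_t} = \sqrt{t}\,\ell$. The first integrand has operator norm
at most $1/4$. The second is a contraction, and
$\EE (U_sP_s)^2 \leq e^{-c_0/t}I$ by (\ref{eq:tail}). Rescale time, and
apply Lemma \ref{lem:Maurey} to the first integral and Proposition
\ref{prop:contraction} to the second. By the choice of $c_1$, each of them
has $\tn{\cdot}$-norm at most $\sqrt{t}\,\ell/4$. Hence
$\tn{X} \geq \tn{a_t} \geq \sqrt{t}\,\ell/4$, as required.

\smallskip
\emph{The upper bound.} Lemma \ref{lem:Maurey} gives
$\tn{a_t} \leq \sqrt{t}\,\ell$, so it suffices to treat $Z = X-a_t$. Given
$\F_t$, the vector $B_t^{1/2}Z$ is centered and has a log-concave density
with respect to the standard Gaussian measure. By Caffarelli's contraction
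theorem \cite{Caf}, the Brenier map $T$ from the Gaussian measure to its
law is $1$-Lipschitz. This map depends continuously on $(\theta_t,B_t)$. We
may thus write $Z = B_t^{-1/2}T(G)$, with $G$ independent of $\F_t$.

For $0<r \leq t$, consider the $\F_t$-measurable symmetric matrices
$Q_r = \frac1r\int_0^rP_s\,ds$. We claim that for every unit vector $v$:
\begin{equation}\label{eq:Q}
\big\|(I-Q_r)B_t^{-1/2}\big\|_{op} \leq \frac{3}{\sqrt{r}}, \qquad
\EE\scalar{Q_rZ,v}^2 \leq e^{-c_0/r}.
\end{equation}
Indeed, $R_s = (I-U_s)/2$ is at least $3/8$ on the range of $I-P_s$. So for
any $y \in \RR^n$:
\[
|(I-Q_r)y| \leq \frac{3}{r}\int_0^r|R_sy|\,ds
\leq \frac{3}{\sqrt{r}}\scalar{B_ry,y}^{1/2}
\leq \frac{3}{\sqrt{r}}\,|B_t^{1/2}y|.
\]
This is the first claim. For $s \leq r$, (\ref{eq:martingale}) and
(\ref{eq:tail}) give
\[
\EE\scalar{P_sZ,v}^2 = \EE\scalar{A_tP_sv,P_sv}
\leq \EE\scalar{A_sP_sv,P_sv} \leq e^{-c_0/r},
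\]
and the second claim follows by averaging over $s$.

Put $r_j = 2^{-j}t$ and $\Delta_j = Q_{r_j}-Q_{r_{j+1}}$. By continuity of
$U_s$, almost surely $P_s=0$ for all small $s$. Therefore:
\[
Z = (I-Q_t)Z+\sum_{j \geq 0}\Delta_jZ.
\]
Corollary \ref{cor:Lipschitz} and (\ref{eq:Q}) show that
$\tn{(I-Q_t)Z} \leq 3\ell/\sqrt{t}$. Again by (\ref{eq:Q}), the random map
$F_j = \frac{\sqrt{r_j}}{8}\Delta_jB_t^{-1/2}T$ is $1$-Lipschitz, and the
covariance of $F_j(G)$ is at most $e^{-c_0/r_j}I$. The second part of
Corollary \ref{cor:Lipschitz} now yields:
\[
\tn{\Delta_jZ} \leq \frac{C\ell}{\sqrt{r_j}}
\exp\Big(-\frac{c_0}{12\lambda r_j}\Big)
= \frac{C\ell}{\sqrt{t}}\;2^{j/2}\exp\Big(-\frac{c_0\,2^j}{12c_1}\Big).
\]
Summing over $j$, we conclude that
$\tn{Z} \leq C'\ell/\sqrt{t} = C''\sqrt{\lambda}\,\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:comparison} and Lemma \ref{lem:lambda} give
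(\ref{eq:main}). For the optimality, let $\gamma_-,\gamma_+ \geq 1$ be the
best constants such that $\tn{G_X} \leq \gamma_-\tn{X}$ and
$\tn{X} \leq \gamma_+\tn{G_X}$ for all centered log-concave $X$ in $E$.

If the $u_i$ are independent and uniform in $[-\sqrt3,\sqrt3]$, then
$X = \sum u_ix_i$ is log-concave, $G_X$ is distributed as $\sum g_ix_i$,
and $\tn{X} \leq \sqrt3\tn{\sum\eps_ix_i}$ by the contraction principle.
Together with Proposition \ref{prop:comparison}, this shows that:
\begin{equation}\label{eq:minus}
\gamma(E) \leq \sqrt3\,\gamma_- \leq C\sqrt{\lambda(E)}.
\end{equation}
Next, let $\eta_j$ be independent symmetric exponential variables of
variance one, and let $Y_1,\ldots,Y_m$ be as in (\ref{eq:doubling}), with
$m \geq 2$. Given the $Y_j$, the sum $\sum\eta_jY_j$ is log-concave. Thus:
\[
c\log m\,\tn{Y_1} \leq \tn{\sum\eta_jY_j} \leq \gamma_+\tn{\sum g_jY_j}
\leq C\gamma_+\sqrt{\log m}\,\tn{\sum Y_j}.
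\]
The first inequality is obtained as in Lemma \ref{lem:lambda}, and the last
is the contraction principle. It follows that
$\lambda(E) \leq C'\gamma_+^2$. In view of (\ref{eq:minus}), we obtain
$\gamma_- \approx \gamma_+ \approx \gamma(E) \approx \sqrt{\lambda(E)}$.
\end{proof}

\section{Equivalence between positions}\label{sec:positions}

We return to convex bodies. To reach the mean-width we use an inequality of
Bizeul \cite[Theorem 1.3]{Biz}, which he applied in the same way to prove
(\ref{eq:known}). It states that if $X$ is uniformly distributed in a
centrally-symmetric convex body $K \subset \RR^n$, then:
\begin{equation}\label{eq:Bizeul}
\big(\EE\norm{G}_K^*\big)^2 \leq 2n\,\EE\norm{X}_K^*.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:bodies}]
Let $X$ be uniform in $K$, so that $G_X = L_KG$. Since
$\norm{X}_K \leq 1$, the left-hand side of (\ref{eq:main}) in $E_K$ gives:
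\[
\sqrt{n}\,L_KM(K) \leq C\gamma(E_K).
\]
The right-hand side of (\ref{eq:main}) in $E_K^*$, with the equivalence of
Gaussian moments, gives
$\EE\norm{X}_K^* \leq C\gamma(E_K^*)L_K\,\EE\norm{G}_K^*$. Inserting this
in (\ref{eq:Bizeul}) and recalling that
$\EE\norm{G}_K^* \approx \sqrt{n}\,M^*(K)$, we get:
\[
M^*(K) \leq C\gamma(E_K^*)\sqrt{n}\,L_K.
\]
Finally, $\vrad(K) \approx \sqrt{n}$, and $L_K \approx 1$ by \cite{KL}.
\end{proof}

\begin{cor}\label{cor:positions}
Let $K \subset \RR^n$ be an isotropic centrally-symmetric convex body.
\begin{enumerate}
\item $K$ is in a $2$-regular M-position with constant
$C\max(\gamma(E_K),\gamma(E_K^*))^2$.
\item With $d$ the Banach--Mazur distance from $E_K$ to $\ell_2^n$:
\[
M(K)M^*(K) \leq C\min\big(\norm{\Rad(E_K)}^2, \log(2d)\big).
\]
\item If $\delta_K(\eps) \geq \eta > 0$ for a single $\eps<2$, then
$M^*(K)/\vrad(K)$, $M(K)\vrad(K)$ and the constant in (1) are bounded in
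terms of $\eps$ and $\eta$ only.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), combine Theorem \ref{thm:bodies} with (\ref{eq:Sudakov}). For (2),
use (\ref{eq:gamma}) and $C_2(E_K),C_2(E_K^*) \leq d$. In (3), all
$x,y \in K$ satisfy
\[
\min(\norm{x+y}_K,\norm{x-y}_K) \leq \max(\eps,2-2\eta) < 2.
\]
So $E_K$ contains no almost isometric copy of $\ell_1^2$, and Pisier's
$K$-convexity theorem \cite{Pis} bounds $\norm{\Rad(E_K)}$ in terms of
$\eps$ and $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2convex}]
By (\ref{eq:gamma}) and (\ref{eq:KM}), we have
$\gamma(E_K^*) \leq C/\sqrt{\alpha}$ and
$\gamma(E_K) \leq C\sqrt{\log(1/\alpha)}$. Apply Theorem \ref{thm:bodies}
and Corollary \ref{cor:positions}. The optimality is shown by the two
examples below.
\end{proof}

In both examples we may assume that $\alpha$ is small, and the dimension
can be taken arbitrarily large. The bodies are invariant under changes of
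signs and under a transitive group of permutations of the coordinates, so
they are isotropic up to scaling.

\begin{example}
The unit ball $K$ of $\ell_p^n$, with $p = 1+C\alpha \leq 2$, is $2$-convex
with constant $\alpha$. Let $q = p/(p-1) \approx 1/\alpha$ and
$n \geq e^q$. Then $\vrad(K) \approx n^{1/q-1/2}$ and
$\EE\norm{G}_q \approx \sqrt{q}\,n^{1/q}$. Hence
$M^*(K) \approx \vrad(K)/\sqrt{\alpha}$.
\end{example}

\begin{example}
Let $k = \lfloor 1/(16\alpha)\rfloor$ and $n = kN$. For
$x = (x^1,\ldots,x^N) \in (\RR^k)^N$ define:
\[
\norm{x}_K^2 = \frac{|x|^2}{k}+\sum_{j=1}^N\norm{x^j}_\infty^2.
\]
Since $\norm{x}_K^2 \leq 2|x|^2$, the parallelogram identity gives
\[
\norm{x}_K^2+\norm{y}_K^2-2\norm{\tfrac{x+y}{2}}_K^2
\geq \frac{\norm{x-y}_K^2}{4k},
\]
so $K$ is $2$-convex with constant $1/(16k) \geq \alpha$. It contains the
cube $(2N)^{-1/2}[-1,1]^n$, whence $\vrad(K) \geq c\sqrt{k}$. On the other
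hand $M(K) \geq c\sqrt{(\log k)/k}$. Thus
$M(K)\vrad(K) \geq c'\sqrt{\log(1/\alpha)}$.
\end{example}

We end with the list of what is now known about an isotropic body which is
$2$-convex with constant $\alpha$:
\begin{itemize}
\item It is in a finite volume-ratio position \cite[Proposition 1.3]{KM}.
\item Its mean-width is within a factor $C/\sqrt{\alpha}$ of the minimum
over all positions of the same volume.
\item It is in a $2$-regular M-position with constant $C/\alpha$.
\item At least half of the directions are $\psi_2$ with constant
$C/\alpha$, by Theorem \ref{thm:2convex} and \cite[Corollary 2.5]{KM}.
\end{itemize}
Thus the isotropic position has all the properties listed for John's
position at the end of \cite[Section 4]{KM}. The small-diameter property of
L\"owner's position cannot be added, by \cite[Example 4.9]{KM}.

\end{document}
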